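\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exm}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\MM{\overline{\mathcal M}}
\def\Sym{\operatorname{Sym}}
\def\pt{\mathrm{pt}}

\title{Denominators of Gromov--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the denominators of Gromov--Witten invariants in all genera. For a projective manifold of dimension $n$, every invariant of genus $g$ and degree $d$, with any number of descendant and Hodge insertions, becomes an integer after multiplication by $(d!)^{2n+1}$ and by the Minkowski number of $2g$. The exponent $2n+1$ is optimal. For quantum cohomology the exponent drops to $n$, and for even $n\ge4$ it cannot drop below $n-1$. The upper bounds hold for every closed symplectic manifold, once the degree is measured by a large multiple of a nearby rational form. The proofs use branched coverings of the moduli space of stable maps and single valued sections over them.
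\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gromov--Witten invariants are rational numbers. In this paper we determine how fast their denominators can grow with the degree. The degree is measured by a symplectic form of the following kind.

\begin{defn}\label{def:free}
Let $(X,\omega)$ be a closed symplectic manifold of real dimension $2n$. We call $\omega$ \emph{free} if there are an $\omega$-tame almost complex structure $J$ and closed $J$-holomorphic submanifolds $D_1,\dots,D_{2n+1}$ of real codimension two, each Poincar\'e dual to $[\omega]$, such that every subcollection of them meets transversally.
\end{defn}

\begin{exm}\label{exm:free}
\begin{enumerate}[(1)]
\item Let $L$ be an ample, globally generated line bundle on a complex projective manifold. By Bertini's theorem a K\"ahler form in $c_1(L)$ is free.
\item If $[\omega]$ is integral, then $\kappa\omega$ is free for all large integers $\kappa$. This follows from the work of Donaldson and Auroux. See Section \ref{sec:donaldson}.
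\end{enumerate}
\end{exm}

For $\beta\in H_2(X;\Z)$ we consider the invariants
\begin{equation}\label{eq:inv}
\int_{[\MM_{g,k}(X,\beta)]^{\rm vir}}\Lambda\cdot\prod_{i=1}^k\psi_i^{a_i}\,\mathrm{ev}_i^*\gamma_i ,
\qquad \gamma_i\in H^*(X;\Z),
\end{equation}
where $\Lambda$ is a monomial in the Chern classes of the Hodge bundle. The virtual class is the one defined by global Kuranishi charts (Section \ref{sec:review}). We write $\nu_p$ for the $p$-adic valuation and $\mu_g$ for the \emph{Minkowski number} of $2g$, defined by
$$
\nu_p(\mu_g)=\sum_{i\ge0}\left\lfloor\frac{2g}{(p-1)p^i}\right\rfloor .
$$
Thus $\mu_0=1$, $\mu_1=24$ and $\mu_2=5760$. The main results are the next two theorems.

\begin{theorem}\label{thmA}
Let $\omega$ be free and put $d=\omega(\beta)\ge0$. Then every invariant \eqref{eq:inv} lies in
$$
\frac1{\mu_g\,(d!)^{2n+1}}\,\Z .
$$
\end{theorem}

\begin{theorem}\label{thmB}
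Let $\omega$ be free, $d=\omega(\beta)\ge0$ and $k\ge3$. For every $\alpha\in H^*(X^k\times\MM_{0,k};\Z)$, the integral of $\alpha$ over $[\MM_{0,k}(X,\beta)]^{\rm vir}$ lies in $(d!)^{-n}\Z$. In particular this holds for the structure constants of the small quantum product.
\end{theorem}

\begin{rem}
There is no assumption on $c_1(X)$. The bounds do not depend on the number of marked points, and they depend on $X$ only through its dimension. For projective manifolds we prove Theorem \ref{thmA} for the algebraic virtual class as well (Remark \ref{rem:alg}).
\end{rem}

Projective space shows that the exponent in Theorem \ref{thmA} is optimal. Let $h\in H^2(\PP^n)$ be the hyperplane class, and write $\tau_a(\gamma)$ for the insertion $\psi^a\,\mathrm{ev}^*\gamma$.

\begin{theorem}\label{thmC}
Let $n\ge1$.
\begin{enumerate}[\rm(1)]
\item For a prime $p>2n$, the degree $p$ invariant $\langle\tau_{(n+1)p+n-2}(1)\rangle_{0,p}$ of $\PP^n$ has $p$-adic valuation $-(2n+1)$.
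\item Let $\mathcal D(n,d)$ be the least common denominator of the genus zero invariants \eqref{eq:inv} of $\PP^n$ of degree at most $d$. Then
$$
\log\mathcal D(n,d)=(2n+1)\,d\log d+O(d)\qquad(d\to\infty).
$$
\end{enumerate}
\end{theorem}

Large denominators also occur without descendants.

\begin{theorem}\label{thmD}
Let $n=2m+2\ge4$ and let $X=\PP(\mathcal O(-1)^{\oplus(m+2)}\oplus\mathcal O)$ be the bundle of lines over $\PP^m$. There is a free K\"ahler form on $X$ such that, for every prime $p>n$, some structure constant of the small quantum product of degree less than $2p$ has denominator divisible by $p^{n-1}$.
\end{theorem}

So the quantum product of this $X$ does not preserve $H^*(X;\Z[1/N])$ for any $N$. For even $n\ge4$ the best exponent in Theorem \ref{thmB} is $n-1$ or $n$. We do not decide between these two values.

We mention two applications.

\begin{cor}\label{cor}
\begin{enumerate}[\rm(1)]
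\item For every closed symplectic manifold $(X,\omega)$ there is a constant $C$ such that the denominator of every nonzero invariant \eqref{eq:inv} divides $\mu_g\cdot\lfloor C\omega(\beta)\rfloor!$.
\item Let $\omega$ be free, and fix the genus and the insertions. For every prime $p$, the generating series of the invariants \eqref{eq:inv}, weighted by $q^{\omega(\beta)}$, converges $p$-adically for $|q|_p<p^{-(2n+1)/(p-1)}$. The small quantum product converges for $|q|_p<p^{-n/(p-1)}$.
\end{enumerate}
\end{cor}

When $X$ is a point, the problem of denominators goes back to Itzykson--Zuber \cite{IZ} and Liu--Xu \cite{LX}. Holmes \cite{Ho} recently proved that the least common denominator of the Hodge integrals of genus $g$ is exactly $\mu_g$. Theorem \ref{thmA} extends his upper bound to all targets, and we obtain the factor $\mu_g$ from level structures as he does. For semipositive $X$ the invariants of Theorem \ref{thmB} are integers \cite{MS}. In real dimension six the denominators of primary invariants are governed by the Gopakumar--Vafa formula \cite{IP}. For general $X$ the closest earlier work is that of Cieliebak--Mohnke \cite{CM}. They define genus zero primary invariants as integer counts divided by $(D\cdot\beta)!$, where $D$ is one Donaldson hypersurface of sufficiently large degree. Thus a bound as in Corollary \ref{cor} (1) is built into their definition for those invariants. The integer valued invariants of Fukaya--Ono \cite{FO} and Bai--Xu \cite{BX} differ in general from the ones studied here.

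Our proofs begin by labelling the intersections of a curve with hypersurfaces, as in \cite{FP,CM}. We allow the curve to be tangent to a hypersurface or to have components inside it, and we label the \emph{connected components} of the intersection. This gives a branched covering of degree $d!$ of the whole compact moduli space. With $2n+1$ hypersurfaces and a level structure, no automorphism survives on the covering. With $n$ hypersurfaces some automorphisms survive, but they act trivially on all nonconstant spheres with $c_1\le0$. We treat these by the method of Fukaya--Oh--Ohta--Ono \cite{FOOO}: a single valued perturbation defines an integral class when each locus of nontrivial isotropy has small virtual dimension.

Sections \ref{sec:statement} and \ref{sec:proof} contain a general integrality criterion and do not involve holomorphic curves. Sections \ref{sec:cov}--\ref{sec:donaldson} apply it to stable maps. Section \ref{sec:lower} proves the lower bounds.

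\section{Global Kuranishi charts: review}\label{sec:review}

This section fixes notation and records what we use about virtual classes. Cohomology means sheaf cohomology. Fix a tame $J$ and $g,k,\beta$. Let $v$ be the real virtual dimension of $\MM_{g,k}(X,\beta;J)$.

\begin{theorem}[\cite{AMS1,AMS2,HS}]\label{thm:chart}
There are a compact Lie group $G$, a smooth $G$-manifold $T$ with finite stabilizers, a $G$-vector bundle $E\to T$ and a continuous equivariant section $s$ with compact zero set $Z$, such that $Z/G=\MM_{g,k}(X,\beta;J)$ and the following hold.
\begin{enumerate}[\rm(i)]
\item The orbifold $T/G$ and the orbibundle $E/G$ are oriented.
\item There is a continuous equivariant map from $T$ to a smooth quasi-projective variety $B$, on which the complexification of $G$ acts algebraically. The variety $B$ carries an equivariant family of connected nodal curves of genus $g$, smooth over a dense open subset. The pullback $\mathcal C\to T$ has $k$ equivariant sections and an invariant continuous map $f:\mathcal C\to X$. For $z\in Z$ the fiber $(C_z,f_z)$ is the stable map represented by $z$, and the action identifies $G_z$ with its automorphism group.
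\item Let $z\in Z$, let $U$ be a linear slice at $z$ and let $\Gamma\subset G_z$ be a subgroup. Then
$$
v^\Gamma(z):=\dim U^\Gamma-\dim E_z^\Gamma
$$
is the real dimension of the $\Gamma$-invariant part of the virtual representation
\begin{equation}\label{eq:tangent}
\operatorname{ind}D_{f_z}+\operatorname{Def}(C_z)-\operatorname{aut}(C_z).
\end{equation}
Here $D_{f_z}$ is the linearized Cauchy--Riemann operator, and the other two terms are the infinitesimal deformations and automorphisms of the marked curve.
\end{enumerate}
\end{theorem}

Put $t=\dim T/G$. After adding a faithful complex representation of $G$ to both $T$ and $E$, we may assume that the generic stabilizer is trivial. The points with nontrivial stabilizer then have codimension at least two, so the orientation defines a homomorphism
\begin{equation}\label{eq:int}
\int:H^t_c(T/G;\Z)\longrightarrow\Z .
\end{equation}
Let $\theta_E$ be the equivariant Thom class, so that $s^*\theta_E\in H^*_G(T,T\setminus Z;\Z)$. Over $\Q$, equivariant cohomology agrees with the cohomology of the quotient. The integral of $\alpha\in H^v_G(T;\Q)$ over the virtual class is by definition
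\begin{equation}\label{eq:vir}
\langle\alpha\rangle=\int\alpha\cup s^*\theta_E\in\Q .
\end{equation}
It is unchanged if $T$ is replaced by an invariant open neighborhood of $Z$. The integrand in \eqref{eq:inv} lies in $H^*_G(T;\Z)$. The integrand in Theorem \ref{thmB} comes from $H^*(T/G;\Z)$. The resulting numbers do not depend on $J$ and are unchanged under deformation of $\omega$ \cite{HS,Hi}.

\section{Statement of the integrality criterion}\label{sec:statement}

We use an equivariant version of the ramified coverings of L.~Smith \cite{Sm}. All spaces are locally compact, separable and metrizable. We write $\Sym^NY=Y^N/S_N$.

\begin{defn}
A \emph{branched covering of degree $N$} of a $G$-space $S$ consists of a proper equivariant map $\pi:Y\to S$ with finite fibers and an invariant function $m:Y\to\Z_{>0}$, such that
$$
x\longmapsto\sum_{y\in\pi^{-1}(x)}m(y)[y]
$$
defines a continuous map $S\to\Sym^NY$.
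\end{defn}

\begin{exm}\label{exm:ops}
\begin{enumerate}[(1)]
\item A pullback of a branched covering is a branched covering of the same degree. A fiber product of branched coverings is a branched covering, and the degrees multiply.
\item Let $\operatorname{Ord}(Y)$ be the space of tuples $(x,y_1,\dots,y_N)$ such that $\sum[y_j]$ is the fiber over $x$, counted with multiplicity. Summing over all permutations of a tuple makes $\operatorname{Ord}(Y)\to S$ a branched covering of degree $N!$. The stabilizer of a tuple fixes every point of $\pi^{-1}(x)$.
\end{enumerate}
\end{exm}

\begin{theorem}\label{thm:criterion}
Let $\pi:Y\to Z$ be a branched covering of degree $N$.
\begin{enumerate}[\rm(1)]
\item If $G$ acts freely on $Y$, then $N\langle\alpha\rangle\in\Z$ for all $\alpha\in H^v_G(T;\Z)$.
\item Suppose that $v^\Gamma(\pi(y))<v$ for every $y\in Y$ and every nontrivial subgroup $\Gamma\subset G_y$. Then $N\langle\alpha\rangle\in\Z$ for all $\alpha\in H^v(T/G;\Z)$.
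\end{enumerate}
\end{theorem}

The covering is given only over $Z$, and $Y$ need not have any smooth structure. For $Y=Z$, part (2) is a cohomological form of the conclusion drawn in \cite{FOOO} from Theorem 3.1 there. In the proof we first extend $Y$ over $T$ and integrate on it by means of a trace. For (2) we then perturb $s$ on the covering, using dimension theory where \cite{FOOO} uses triangulations.

\section{Single valued sections on a branched covering: proof of Theorem \ref{thm:criterion}}\label{sec:proof}

\begin{lem}\label{lem:extend}
After shrinking $T$, the covering $Y$ extends to a branched covering $\pi:\widetilde Y\to T$ of degree $N$. Moreover $T$ is covered by the $G$-translates of finitely many linear slices $U$ at points $z\in Z$, such that $E|_U\cong U\times E_z$ equivariantly and the stabilizer of each point of $\pi^{-1}(U)$ is contained in $G_y$ for some $y\in\pi^{-1}(z)$.
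\end{lem}

\begin{proof}
A map of compact metric spaces with finite fibers does not lower covering dimension \cite[\S1.12]{En}. So $Y$ is finite dimensional. It has finitely many orbit types, and hence embeds equivariantly in a finite dimensional representation $V$ of $G$ \cite{Mo}. The covering gives an equivariant map $\sigma:Z\to\Sym^NV$.

The power sums of degree at most $N$ embed $\Sym^NV$ as a closed invariant semialgebraic subset of a representation of $G$. All its fixed sets are semialgebraic, hence Euclidean neighborhood retracts. By Jaworowski's theorem \cite{Ja} it is therefore an equivariant Euclidean neighborhood retract. So $\sigma$ extends equivariantly to a neighborhood of $Z$, which we take as the new $T$. Let $\widetilde Y\subset T\times V$ be the set of $(x,w)$ such that $w$ occurs in $\sigma(x)$, with the multiplicity with which it occurs.

If $U$ is a small slice at $z$, then $\pi^{-1}(U)$ is a disjoint union of neighborhoods of the points of $\pi^{-1}(z)$, which $G_z$ permutes. This gives the assertion on stabilizers. Finitely many slices suffice near the compact set $Z$.
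\end{proof}

Let $\bar\pi:\widetilde Y/G\to T/G$ be the induced map.

\begin{lem}\label{lem:trace}
There is a homomorphism $\int_Y:H_c^t(\widetilde Y/G;\Z)\to\Z$ with $\int_Y\circ\,\bar\pi^*=N\int$.
\end{lem}

\begin{proof}
A section of $\bar\pi_*\Z$ over an open set is an invariant locally constant function $\varphi$ on its preimage in $\widetilde Y$. The function $x\mapsto\sum_{\pi(y)=x}m(y)\varphi(y)$ is invariant and locally constant. This defines a map of sheaves $\bar\pi_*\Z\to\Z$ whose composition with $\Z\to\bar\pi_*\Z$ is multiplication by $N$. Since $\bar\pi$ is proper with finite fibers, $H_c^*(\widetilde Y/G;\Z)=H_c^*(T/G;\bar\pi_*\Z)$. We compose the induced map with \eqref{eq:int}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion} (1)]
By Lemma \ref{lem:trace},
\begin{equation}\label{eq:up}
N\langle\alpha\rangle=\int_Y\pi^*(\alpha\cup s^*\theta_E).
\end{equation}
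By Lemma \ref{lem:extend}, $G$ acts freely on $\widetilde Y$. So its integral equivariant cohomology with support in $Y$ is the integral cohomology of $\widetilde Y/G$ with support in $Y/G$. The integrand in \eqref{eq:up} is thus an integral class with compact support.
\end{proof}

\begin{lem}\label{lem:perturb}
Under the hypothesis of Theorem \ref{thm:criterion} {\rm(2)}, there is a continuous equivariant section $s'$ of $\pi^*E$ which equals $\pi^*s$ outside a compact set, such that the orbits of zeros of $s'$ with nontrivial stabilizer form a set of covering dimension less than $v$.
\end{lem}

\begin{proof}
We use the following fact. If $K$ is a compact metric space of dimension at most $a$, then the maps $K\to\R^b$ whose zero set has dimension at most $a-b$ form a residual subset of $C(K,\R^b)$. (Negative dimension means that the set is empty.) Indeed, $K$ is the union of a $\sigma$-compact set of dimension less than $b$ and a set of dimension at most $a-b$, and the maps with no zero on a given compact set of dimension less than $b$ are open and dense \cite[\S\S1.5, 1.9]{En}.

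Let $A$ be a relatively compact invariant open neighborhood of $Y$ in $\widetilde Y$. Let $\mathcal S$ be the Banach space of continuous equivariant sections of $\pi^*E$ vanishing outside $A$. For $\eta\in\mathcal S$, all zeros of $s'=\pi^*s+\eta$ lie in $A$.

The orbits in $A$ with nontrivial stabilizer are covered by countably many compact sets $K\subset A\cap\pi^{-1}(U)$, with $U$ as in Lemma \ref{lem:extend}, such that $K$ injects into $\widetilde Y/G$ and all points of $K$ have the same stabilizer $\Gamma\ne1$. The map $\pi:K\to U^\Gamma$ has finite fibers, so $\dim K\le\dim U^\Gamma$.

On $K$ an equivariant section takes values in $E_z^\Gamma$. The restriction map $\mathcal S\to C(K,E_z^\Gamma)$ is onto: extend equivariantly to $G\cdot K$, then apply Tietze's theorem, cut off and average. So it is an open map, and the preimage of a residual set is residual. For a residual set of $\eta$, the zero set of $s'$ in $K$ therefore has dimension at most $v^\Gamma(z)<v$. The lemma follows from Baire's theorem and the countable sum theorem for dimension.
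\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion} (2)]
The linear homotopy shows that $\pi^*s$ may be replaced by $s'$ in \eqref{eq:up}. Let $Z'\subset\widetilde Y/G$ be the zero set of $s'$, and let $Z''\subset Z'$ be the part with nontrivial stabilizer. Both are compact, and $H^v(Z'';\Z)=0$ by Lemma \ref{lem:perturb}. Hence $\bar\pi^*\alpha$ vanishes on an open neighborhood $O$ of $Z''$. It lifts to an integral class $\alpha'$ with support in the complement of $O$.

The rational class $\alpha'\cup s'^*\theta_E$ has support in the compact set $Z'\setminus O$, which lies in the open set of free orbits. By excision it can be computed on that open set. There $s'^*\theta_E$ is integral. So the integrand in \eqref{eq:up} again comes from $H^t_c(\widetilde Y/G;\Z)$.
\end{proof}

\section{Two branched coverings of the moduli space}\label{sec:cov}

By a \emph{nef hypersurface} we mean a closed $J$-holomorphic submanifold $D\subset X$ of real codimension two which has nonnegative intersection number with every closed $J$-holomorphic curve. We write $\beta_a$ for the class of an irreducible component $C_a$ of a stable map.

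\begin{prop}\label{prop:YD}
Let $D$ be a nef hypersurface with $d=D\cdot\beta>0$. The set $Y_D$ of pairs $(z,K)$, where $z\in Z$ and $K$ is a connected component of $f_z^{-1}(D)$, is a branched covering of $Z$ of degree $d$.
\end{prop}

\begin{proof}
The set $\Delta=f^{-1}(D)\cap\mathcal C|_Z$ is compact. We give $Y_D$ the quotient topology from $\Delta$. It is the middle space in the monotone-light factorization of $\Delta\to Z$, so it is compact and metrizable \cite[Chapter VIII]{Wh}. The group $G$ acts on it continuously.

By positivity of intersections (see \cite[\S7]{CM}), an irreducible component of $C_z$ either is mapped into $D$ or meets $D$ in finitely many points, each branch having positive local index. So there are finitely many $K$ over $z$, and each is a point or a connected union of irreducible components. Put
$$
m(K)=\sum_{C_a\subset K}D\cdot\beta_a+\sum(\text{local indices of the other branches through points of }K).
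$$
These numbers add up to $d$. If $K=C_z$ then $m(K)=d$. Otherwise the second sum is not empty. In both cases $m(K)>0$.

To prove continuity at $z$, choose arbitrarily small disjoint open neighborhoods $O_K$ in $\mathcal C|_Z$ of the sets $K$ over $z$. Over a small neighborhood $W$ of $z$, the set $\Delta$ lies in their union. So the pullback to $\mathcal C|_W$ of the Thom class of $D$ is a sum of classes $c_K$ with support in $\Delta\cap O_K$. For $z'\in W$ we have
$$
\langle c_K,[C_{z'}]\rangle=\sum_{K'\subset O_K\cap C_{z'}}m(K').
$$
The pairing of a cohomology class with the fibers of a family of nodal curves is locally constant. So the right side equals $m(K)$ for $z'$ near $z$, as required.
\end{proof}

The second covering is the usual one given by level structures. We include the argument because our curves need not be stable.

\begin{prop}\label{prop:level}
For every odd prime $\ell$ there is a branched covering $Y_\ell\to Z$ of degree $|\mathrm{Sp}_{2g}(\F_\ell)|$ such that the stabilizer of any point over $z$ acts trivially on $H^1(C_z;\Z)$.
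\end{prop}

\begin{proof}
Over the locus $B^\circ\subset B$ of smooth curves, the symplectic bases of $H^1(C_b;\F_\ell)$ form a finite \'etale cover. Let $B'$ be the normalization of $B$ in it. The groups $G$ and $\mathrm{Sp}_{2g}(\F_\ell)$ have commuting actions on $B'$, and $B=B'/\mathrm{Sp}_{2g}(\F_\ell)$. Summing over the finite group makes $B'\to B$ a branched covering of the stated degree. Let $Y_\ell$ be its pullback.

Let $b\in B$ be the image of $z$, and let $\gamma\in G_z$ fix a point $b'\in B'$ over $b$. For $u\in B^\circ$ in a small $\gamma$-invariant neighborhood $W$ of $b$, the specialization map $H^1(C_b;\F_\ell)\to H^1(C_u;\F_\ell)$ is defined. It is injective, since collapsing the vanishing cycles is surjective on $H_1$. So each point of $B'$ over $W\cap B^\circ$ determines an injection $\iota:H^1(C_b;\F_\ell)\to\F_\ell^{2g}$, which is a locally constant function of the point.

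Let $W'$ be the component of the preimage of $W$ which contains $b'$. The part of $W'$ over $B^\circ$ is $\gamma$-invariant, and it is connected because $B'$ is normal. Hence $\iota\circ\gamma^*=\iota$, and $\gamma$ acts trivially on $H^1(C_b;\F_\ell)=H^1(C_b;\Z)/\ell$. By Minkowski's lemma, an integer matrix of finite order which is the identity modulo $\ell\ge3$ is the identity.
\end{proof}

\section{Automorphisms of a labelled stable map: proof of Theorem \ref{thmA}}\label{sec:aut}

Let $(C,f)$ be a stable map of genus $g$ and let $\gamma$ be an automorphism of it. For $g\ge1$ the \emph{core} $C_0$ is the smallest connected subcurve of arithmetic genus $g$. The curve $C$ is obtained from $C_0$ by attaching trees of spheres. An automorphism of a tree of spheres has positive Lefschetz number, and hence has a fixed point.

\begin{lem}\label{lem:region}
Suppose that $\gamma$ acts trivially on $H^1(C;\Z)$, and that it has a fixed point if $g=1$. Let $C_a$ be a component on which $\gamma$ is not the identity. Then $C_a$ is rational, and there are points $x,x'\in C_a$, possibly equal, with the following properties.
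\begin{enumerate}[\rm(i)]
\item They have at most two preimages in all on the normalization of $C_a$.
\item The connected component $R$ of $C\setminus\{x,x'\}$ which contains $C_a\setminus\{x,x'\}$ is obtained from $C_a\setminus\{x,x'\}$ by attaching trees of spheres.
\item $\gamma$ has no fixed point in $R$.
\end{enumerate}
\end{lem}

\begin{proof}
First let $g\ge1$. The automorphism $\gamma$ acts trivially on $H^1$ of the dual graph and on $H^1$ of the normalization of $C$. In particular it preserves each component of positive geometric genus. Attach to each vertex of the dual graph of $C_0$ as many loops as its geometric genus, and let $\gamma$ fix these loops. The resulting graph has first Betti number $g$ and no vertex of valence one. An automorphism of such a graph which is trivial on homology is the identity if $g\ge2$, and is a rotation of a circle if $g=1$. In the latter case $\gamma$ has a fixed point on $C_0$, since collapsing the trees is equivariant, so the rotation is trivial.

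Thus $\gamma$ preserves every component of $C_0$ and fixes every branch at a node of $C_0$. It is the identity on components of genus at least two, being trivial on their cohomology. On a component of genus one it is a translation with a fixed point, so again the identity. If $g=0$, choose a fixed point of $\gamma$ and call it $C_0$.

In all cases $C_a$ is rational. Suppose that $\gamma(C_a)=C_a$. Then $\gamma$ rotates the normalization of $C_a$, and we let $x,x'$ be the images of its two fixed points. If $C_a\subset C_0$, the two fixed points are the branches of $C_a$ at the nodes of $C_0$. Otherwise one of them is the point of $C_a$ nearest to $C_0$. So every other node on $C_a$ is the point of attachment of a tree, which $\gamma$ moves off itself.

Suppose that $\gamma(C_a)\ne C_a$. Then $C_a\not\subset C_0$. Let $x=x'$ be the point of $C_a$ nearest to $C_0$. The components $C_a$ and $\gamma(C_a)$ are distinct and have the same distance from $C_0$, so $\gamma(R)\cap R=\emptyset$.
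\end{proof}

\begin{lem}\label{lem:move}
In the situation of Lemma \ref{lem:region}, let $D$ be a nef hypersurface with $D\cdot\beta_a>0$ which contains neither $f(x)$ nor $f(x')$. Then $\gamma(K)\ne K$ for some connected component $K$ of $f^{-1}(D)$.
\end{lem}

\begin{proof}
Some $K$ meets $C_a$. It avoids $x$ and $x'$, so it lies in $R$, and it is a point or a tree of spheres. If $\gamma$ preserved $K$, it would have a fixed point in $R$.
\end{proof}

We prove Theorem \ref{thmA} in a more general form, which is needed in Section \ref{sec:lower}.

\begin{theorem}\label{thm:general}
Let $D_1,\dots,D_r$ be nef hypersurfaces. Suppose that for every nonconstant irreducible $J$-holomorphic curve and every two points of $X$, some $D_i$ has positive intersection number with the curve and contains neither point. If $Z\neq\emptyset$, then
$$
\mu_g\prod_{i=1}^r(D_i\cdot\beta)!\cdot\langle\alpha\rangle\in\Z
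\qquad\text{for all }\alpha\in H_G^v(T;\Z).
$$
\end{theorem}

\begin{proof}
Let $Y$ be the fiber product of $Y_\ell$ and the coverings $\operatorname{Ord}(Y_{D_i})$ with $D_i\cdot\beta>0$. Let $\gamma$ fix a point of $Y$ over $(C,f)$. Then $\gamma$ acts trivially on $H^1(C;\Z)$ and preserves every connected component of $f^{-1}(D_i)$ for these $i$. We claim that $\gamma=1$.

We first check that $\gamma$ has a fixed point if $g=1$. This is clear if $k\ge1$. If $k=0$, then $f$ is nonconstant by stability. So some $D_i$ with $D_i\cdot\beta>0$ does not contain $f(C_0)$. Any connected component of $f^{-1}(D_i)$ is then a point or a tree of spheres, and contains a fixed point.

By Lemma \ref{lem:move} and the hypothesis, $\gamma$ is the identity on every nonconstant component. Suppose that it is not the identity on a constant component $C_a$. The set $R$ of Lemma \ref{lem:region} contains no marked point and no nonconstant component, since these are fixed. By stability $C_a$ has at least three special points, so one of them lies in $R$. It is the point of attachment of a tree of constant spheres without marked points. This contradicts stability and proves the claim.

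By Theorem \ref{thm:criterion} (1), the number $|\mathrm{Sp}_{2g}(\F_\ell)|\prod(D_i\cdot\beta)!\,\langle\alpha\rangle$ is an integer for every odd prime $\ell$. The greatest common divisor of these group orders is $\mu_g$. This is classical; see \cite[Lemma 2.2]{Ho}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $J$ and $D_1,\dots,D_{2n+1}$ as in Definition \ref{def:free}. Each $D_i$ is positive on all nonconstant $J$-holomorphic curves. By transversality a point lies on at most $n$ of the $D_i$, so one of the $D_i$ misses any two given points. Theorem \ref{thm:general} applies.
\end{proof}

\begin{rem}\label{rem:alg}
In the proof of Theorem \ref{thm:general} the manifold structure of $T$ served only to define \eqref{eq:int} and to ensure that $Z$ has finite dimension and finitely many orbit types. The proof therefore covers the algebraic virtual class \cite{BF} of a projective manifold.

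Indeed, that class is the intersection of a cone $\mathfrak C$, inside a vector bundle $E_1$ on the moduli stack, with the zero section. Let $W$ be the direct image of a high power of a relatively ample line bundle on the universal curve. Automorphisms act faithfully on its fibers. Let $Z$ be the bundle of unitary frames of $W$, with $G$ the unitary group. A frame embeds the curve in a projective space, so $Z$ maps to the smooth variety $B$ of embedded nodal curves with $H^1(\mathcal O(1))=0$. Let $T$ be the pullback of $\mathfrak C\oplus W$ to $Z$, let $E$ be the pullback of $E_1\oplus W$ to $T$, and let $s$ be the tautological section. The generic stabilizers of $\mathfrak C\oplus W$ are trivial. So its fundamental cycle is an integral cycle on the coarse space $T/G$, which defines \eqref{eq:int}. With this choice \eqref{eq:vir} is the algebraic invariant.
\end{rem}

\section{Estimate of the invariant index: proof of Theorem \ref{thmB}}\label{sec:index}

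In this section $g=0$ and $k\ge3$. We use only the first $n$ hypersurfaces of Definition \ref{def:free}.

\begin{lem}\label{lem:generic}
There is a tame $J$ for which $D_1,\dots,D_n$ are holomorphic and the following holds. For every nonconstant $J$-holomorphic sphere with $c_1\le0$ and every two points of its image, one of $D_1,\dots,D_n$ contains neither point.
\end{lem}

\begin{proof}
For $I\subset\{1,\dots,n\}$ put $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=X$. We vary the given almost complex structure by conjugating it with automorphisms of $TX$ which are close to the identity and preserve each $TD_i$ along $D_i$. In local coordinates in which the $D_i$ are coordinate subspaces, one sees that this produces all infinitesimal variations of $J|_{TD_I}$ with small support in $D_I\setminus\bigcup_{i\notin I}D_i$.

A simple sphere which lies in $D_I$ and in no other $D_i$ has an injective point in that open set. So the standard transversality argument \cite[\S\S3.2, 3.4]{MS} applies inside each $D_I$. For generic $J$, such spheres with two distinct marked points form manifolds of the expected dimension, and their evaluation maps to $D_I\times D_I$ are transverse to all the submanifolds $D_{I\cup I'}\times D_{I\cup I''}$.

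Suppose that the conclusion fails for such a $J$. We may replace the sphere by its underlying simple sphere, of class $\beta'$ with $c_1(\beta')\le0$. Let $I$ be the set of $i$ such that $D_i$ contains it. Then for some partition $I'\sqcup I''$ of the complement of $I$, a pair of distinct points of the sphere is mapped to $D_{I\cup I'}\times D_{I\cup I''}$. (If the two given points coincide, take $I''=\emptyset$.) This submanifold has codimension $2(n-|I|)$ in $D_I\times D_I$. But the moduli space has dimension
$$
2\bigl(n-|I|-1+c_1(\beta')-|I|\,\omega(\beta')\bigr)<2(n-|I|).
$$
This contradicts transversality.
\end{proof}

The next proposition adapts \cite[Proposition 12.1]{FOOO}, which treats discs in manifolds where all nonconstant spheres have $c_1>0$.

\begin{prop}\label{prop:index}
Let $z\in Z$ represent $(C,f)$, and let $\Gamma\subset G_z$ be a nontrivial subgroup which acts as the identity on every nonconstant component with $c_1\le0$. Then $v^\Gamma(z)\le v-2$.
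\end{prop}

\begin{proof}
There is a unique component on which the paths to the first three marked points start from three distinct points. We take it as the root of the dual tree. The group $\Gamma$ acts on it as the identity.

Let $C_a$ be any other component. Put $c_a=c_1(\beta_a)$. Let $s_a$ be its number of special points and $o_a$ the size of its $\Gamma$-orbit. Its stabilizer $\Gamma_a$ fixes the node joining it to its parent, and so acts on $C_a$ through a cyclic group of rotations, of order $m_a$ say. Put $\epsilon_a=1$ if $\Gamma_a$ acts trivially on the smoothing parameter of that node, and $\epsilon_a=0$ otherwise. Let $\bar s_a$ be the number of points of $C_a/\Gamma_a$ which are branch values or images of special points.

We compute the invariant part of \eqref{eq:tangent}, counting half the real dimension. The invariant index of $D_f$ is the index for the induced map $C/\Gamma\to X$; compare \cite[\S12]{FOOO}. The orbit of $C_a$ contributes $c_a/m_a$ to it. The invariant deformations of $C_a$ with its special points, minus the invariant infinitesimal automorphisms, have dimension $\bar s_a-3$. The node contributes $\epsilon_a$. The root contributes equally to $v$ and to $v^\Gamma(z)$. Hence
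\begin{equation}\label{eq:diff}
\frac{v-v^\Gamma(z)}2=\sum_a\,(o_a\delta_a-\bar\delta_a),
\qquad
\begin{aligned}
\delta_a&=c_a+s_a-2,\\
\bar\delta_a&=c_a/m_a+\bar s_a-3+\epsilon_a,
\end{aligned}
\end{equation}
where $a$ runs over representatives of the orbits other than the root.

We claim that
\begin{equation}\label{eq:local}
c_a/m_a+\bar s_a\le c_a+s_a .
\end{equation}
For $m_a=1$ this is an equality. Let $m_a>1$. One of the two fixed points is special, so $\bar s_a\le s_a+1$. If $C_a$ is nonconstant, then $c_a$ is a positive multiple of $m_a$, so $c_a/m_a\le c_a-1$. If $C_a$ is constant, then $c_a=0$ and $s_a\ge3$. In that case either both fixed points are special and $\bar s_a\le s_a$, or $\bar s_a=2+(s_a-1)/m_a\le s_a$. This proves \eqref{eq:local}, that is, $\delta_a-\bar\delta_a\ge1-\epsilon_a$.

If $o_a>1$, then $C_a$ is constant or $c_a\ge1$, and in both cases $\delta_a\ge0$. So each term in \eqref{eq:diff} is at least $1-\epsilon_a\ge0$.

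Finally, among the components on which $\Gamma$ does not act as the identity, let $C_a$ be one nearest to the root. Its parent is fixed pointwise. Hence $\Gamma$ preserves $C_a$ and rotates it nontrivially, and $\epsilon_a=0$. So the sum \eqref{eq:diff} is at least $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For $d=0$ the moduli space is empty or equal to $X\times\MM_{0,k}$, and there is nothing to prove. For $d>0$ take $J$ as in Lemma \ref{lem:generic}. Let $Y$ be the fiber product of $\operatorname{Ord}(Y_{D_1}),\dots,\operatorname{Ord}(Y_{D_n})$. It has degree $(d!)^n$. By Lemmas \ref{lem:move} and \ref{lem:generic}, the stabilizer of a point of $Y$ acts as the identity on each nonconstant component with $c_1\le0$. Proposition \ref{prop:index} shows that Theorem \ref{thm:criterion} (2) applies.
\end{proof}

\section{Free symplectic forms: proof of Corollary \ref{cor}}\label{sec:donaldson}

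\begin{proof}[Proof of Example \ref{exm:free} (2)]
Let $J_0$ be compatible with $\omega$ and let $L$ be a prequantum line bundle. Norms refer to the metric defined by $\kappa\omega$ and $J_0$. We use the following theorem of Donaldson and Auroux \cite{Do,Au}. For large $\kappa$, any asymptotically holomorphic sequence of sections of $(L^\kappa)^{\oplus j}$ has an asymptotically holomorphic perturbation, of any prescribed small $C^1$ size, which is transverse to zero uniformly in $\kappa$.

Uniform transversality is $C^1$-open. So we can apply the theorem in turn to all subsets $I$ of $\{1,\dots,2n+1\}$. We obtain sections $\sigma_1,\dots,\sigma_{2n+1}$ of $L^\kappa$ with $|\bar\partial\sigma_i|=O(\kappa^{-1/2})$ such that every $\sigma_I=(\sigma_i)_{i\in I}$ is uniformly transverse to zero. Put $D_i=\sigma_i^{-1}(0)$.

Given $x\in X$, let $I$ be the set of $i$ with $x\in D_i$. On a neighborhood of $x$ which misses the other $D_j$, the map $\nabla\sigma_I$ has a right inverse $\rho$ bounded independently of $x$ and $\kappa$. There the endomorphism
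$$
J_0+\rho\circ(\sqrt{-1}\,\nabla\sigma_I-\nabla\sigma_I\circ J_0)
$$
is $O(\kappa^{-1/2})$-close to $J_0$, and $\nabla\sigma_I$ intertwines it with $\sqrt{-1}$. A partition of unity gives an endomorphism $A$ of $TX$, equally close to $J_0$, with $\nabla\sigma_i\circ A=\sqrt{-1}\,\nabla\sigma_i$ along each $D_i$. For large $\kappa$, the endomorphism $J=A(-A^2)^{-1/2}$ is a tame almost complex structure with the same property. So each $D_i$ is $J$-holomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Choose an $\omega$-tame $J$ and a symplectic form with rational class which also tames $J$. Some multiple $\omega'$ of this form is free, and $\omega'$ has the same invariants as $\omega$. There is a constant $C'$ with $\omega'(\beta)\le C'\omega(\beta)$ for all classes of $J$-holomorphic stable maps. Since $(d!)^{2n+1}$ divides $((2n+1)d)!$, Theorem \ref{thmA} gives the assertion with $C=(2n+1)C'$.

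(2) By Gromov compactness only finitely many classes contribute in each degree. Now use Theorems \ref{thmA} and \ref{thmB} and the inequality $\nu_p(d!)\le d/(p-1)$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

All invariants in this section have genus zero, and we omit the genus from the notation. The targets are toric. Their symplectic and algebraic invariants are given by the same localization formula \cite{Hi,GP}, so we may use results from the algebraic theory. We write $[\,\cdot\,]_+$ for the polynomial part of a Laurent series in $z^{-1}$, and $(\cdot,\cdot)$ for the Poincar\'e pairing.

\subsection{Proof of Theorem \ref{thmC}}

Givental's formula \cite{Gi1} for $\PP^n$ states that, for $0\le i\le n$ and $d\ge1$,
\begin{equation}\label{eq:givental}
\sum_{c=0}^n\Bigl\langle h^i,\frac{h^c}{z-\psi}\Bigr\rangle_d\,h^{n-c}
=\frac{(h+dz)^i}{\prod_{j=1}^d(h+jz)^{n+1}} .
\end{equation}
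Let $p>2n$ be prime and put $b=(n+1)p+n$. Take $i=0$ and the coefficient of $h^n$. With the string equation this gives
$$
\lambda:=\langle\tau_{b-2}(1)\rangle_p=\langle1,\tau_{b-1}(1)\rangle_p
=\frac1{(p!)^{n+1}}\,[x^n]\prod_{j=1}^p\Bigl(1+\frac xj\Bigr)^{-n-1}.
$$
Only the factor $j=p$ in the product has coefficients which are not $p$-integral. So $p^n$ times the coefficient of $x^n$ is congruent to $(-1)^n\binom{2n}n$ modulo $p$, which is a unit. Hence $\nu_p(\lambda)=-(2n+1)$. This proves (1).

The upper bound in (2) follows from Theorem \ref{thmA}. For the lower bound put
$$
S(z)\gamma=\gamma+\sum_{d>0}\sum_cq^d\Bigl\langle\frac\gamma{z-\psi},h^c\Bigr\rangle_dh^{n-c}.
$$
This operator is homogeneous of degree zero when $\deg h=\deg z=1$ and $\deg q=n+1$. Its inverse is the adjoint of $S(-z)$. We use the formula of Kontsevich--Manin \cite{KM}: in a generating series of invariants with at least three marked points, each insertion $t(\psi)$ may be replaced by $[St]_+(\bar\psi)$. Here $t$ is a polynomial with coefficients in cohomology, and $\bar\psi$ is pulled back from the moduli space of stable curves.

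Let $k\ge2$, and write $nk=(n+1)e+j$ with $0\le j\le n$. We use marked points $0,1,\dots,k$. At the point $0$ we insert $t_0(\psi)$, where
$$
t_0=[S^{-1}h^{n-j}z^{k-2}]_+ .
$$
It is replaced by $h^{n-j}\bar\psi_0^{\,k-2}$, and $\bar\psi_0^{\,k-2}$ is the point class of $\MM_{0,k+1}$. At the other points we insert $\tau_b(1)$. Only the constant term of $[Sz^b]_+$ then contributes, and by homogeneity it is $\lambda q^ph^n$. The $k$th quantum power of $h^n$ is $q^eh^j$. Therefore
\begin{equation}\label{eq:power}
\sum_dq^d\langle t_0(\psi),\tau_b(1),\dots,\tau_b(1)\rangle_d=\lambda^kq^{pk+e}.
\end{equation}

By homogeneity the coefficients of $t_0$ are $1$ and, up to sign, two point invariants of degree at most $k$. By Theorem \ref{thmA} their valuations are at least $-(2n+1)k/(p-1)$. So \eqref{eq:power} shows that some invariant of degree at most $(p+1)k$ has valuation at most $-(2n+1)k(1-1/(p-1))$. Taking $k=\lfloor d/(p+1)\rfloor$, we obtain
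$$
\log\mathcal D(n,d)\ge(2n+1)\sum_{2n<p\le d/2-1}\Bigl(\frac dp-O\Bigl(1+\frac d{p^2}\Bigr)\Bigr)\log p .
$$
By the estimates of Mertens and Chebyshev the right side is $(2n+1)d\log d+O(d)$. \qed

\subsection{Proof of Theorem \ref{thmD}}

Put $r=m+3$, so that the fiber of $X\to\PP^m$ is $\PP^{r-1}$. The toric divisors of $X$ have classes $h$ ($m+1$ times), $\xi-h$ ($m+2$ times) and $\xi$. The classes $h$ and $\xi$ are globally generated and span the nef cone. We have $h^{m+1}=0$, $c_1=r\xi-h$ and $\pt=h^m(\xi-h)^{m+2}$. We take a K\"ahler form in $h+\xi$ and write a curve class as $(a,e)=(h\cdot\beta,\xi\cdot\beta)$. Let $\{\phi_c\}$ and $\{\phi^c\}$ be dual bases of $H^*(X;\Z)$.

Fix a prime $p>n$. Theorem \ref{thm:general}, applied to $2n+1$ general members of each of $|h|$ and $|\xi|$, gives:
\begin{equation}\label{eq:small}
\text{all invariants of class $(a,e)$ with $a<p$ and $e<p$ are $p$-integral.}
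\end{equation}
Call a rational number \emph{negligible} if its valuation is greater than $-(n-1)$. By the divisor equation for $\xi$, it is enough to derive a contradiction from the following hypothesis:
\begin{equation}\label{eq:hyp}
\langle\phi_c,\phi_{c'}\rangle_{(p,e)}\text{ is negligible for all $c,c'$ and all $1\le e<p$.}
\end{equation}

\begin{lem}\label{lem:desc}
Under \eqref{eq:hyp}, all one point and two point descendant invariants of class $(p,e)$ with $0\le e<p$ are negligible.
\end{lem}

\begin{proof}
For $e=0$ they vanish, since the complex virtual dimension is at most $n-1-p<0$. For $\beta=(p,e)$, the divisor equation and the topological recursion relation give
$$
e\langle\gamma,\tau_{j+1}(\phi)\rangle_\beta+\langle\gamma,\tau_j(\xi\phi)\rangle_\beta
=\sum_{\substack{\beta_1+\beta_2=\beta\\ \beta_1\ne0}}\sum_c
\langle\tau_j(\phi),\phi_c\rangle_{\beta_1}\langle\phi^c,\xi,\gamma\rangle_{\beta_2}.
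$$
In each product at most one factor has $h$-degree $p$, and \eqref{eq:small} applies to any factor which does not. For $1\le e<p$ the number $e$ is a $p$-adic unit. So the two point case follows by induction on $j$. The one point case follows by the string equation.
\end{proof}

We use the mirror theorem for toric manifolds \cite{Br,CCIT}. Put $I=\sum_{a,e\ge0}Q^aq^eI_{a,e}$, where
$$
I_{a,e}=\left(\frac{\prod_{j\le0}(\xi-h+jz)}{\prod_{j\le e-a}(\xi-h+jz)}\right)^{m+2}
\frac1{\prod_{j=1}^a(h+jz)^{m+1}\prod_{j=1}^e(\xi+jz)} ,
$$
and define $t$ by $t(-z)=[zI-z]_+$. The theorem states that
\begin{equation}\label{eq:mirror}
zI=z+t(-z)+\sum_{a,e,j,c}\frac{Q^aq^e}{j!}
\Bigl\langle\underbrace{t(\psi),\dots,t(\psi)}_j,\frac{\phi_c}{z-\psi}\Bigr\rangle_{(a,e)}\phi^c ,
\end{equation}
where unstable terms are omitted. The term $I_{a,e}$ is homogeneous of degree $a-re$, so $t$ is divisible by $Q$. It is $p$-integral for $a,e<p$.

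From now on all congruences are modulo $p$ and $q^p$. Let $F(z)$ be $p^{n-1}$ times the coefficient of $Q^p$ in $zI$. Put $x=q/z^r$ and $A(x)=\sum_{e<p}x^e/(e!)^r$.

\begin{lem}\label{lem:F}
Modulo $q^p$ the series $F$ is $p$-integral, and
$$
F\equiv(-1)^{m+1}\binom{2m}m\,z^{p+1-n}A(x)\,\pt .
$$
\end{lem}

\begin{proof}
For $e<p$ we have
$$
I_{p,e}=\frac{(\xi-h)^{m+2}}{(h+pz)^{m+1}}\cdot
\frac{\prod_{j=1}^{p-1-e}(\xi-h-jz)^{m+2}}{\prod_{j=1}^{p-1}(h+jz)^{m+1}\prod_{j=1}^e(\xi+jz)} .
$$
After multiplication by $p^{n-1}=p^{2m+1}$, the first fraction is $p$-integral and congruent to $(-1)^m\binom{2m}mz^{-2m-1}\pt$. The second fraction is $p$-integral, and since it multiplies $\pt$ we may put $h=\xi=0$ in it. Wilson's theorem gives $(p-1)!\equiv-1$ and $(-1)^{p-1-e}(p-1-e)!\equiv-1/e!$. So the second fraction becomes $-1/(e!)^r$ times a power of $z$. The power is determined by homogeneity.
\end{proof}

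For a polynomial $w(z)$ with coefficients in $H^*(X;\Q)[[q]]$ put
$$
\Theta_w(z)=w(-z)+\sum_{e>0}\sum_cq^e\Bigl\langle w(\psi),\frac{\phi_c}{z-\psi}\Bigr\rangle_{(0,e)}\phi^c .
$$
Up to the sign of $z$, these vectors form a tangent space of Givental's Lagrangian cone at $Q=0$. Such a tangent space is isotropic and is stable under multiplication by $z$ \cite[Theorem 1]{Gi2}. Consequently
\begin{equation}\label{eq:poly}
(\Theta_w(z),\Theta_{w'}(-z))\text{ contains no negative power of }z .
\end{equation}

Consider the coefficient of $Q^p$ in \eqref{eq:mirror}, modulo $q^p$. The terms with $j=0$ are negligible by Lemma \ref{lem:desc}. In a term with $j\ge1$ we have $a<p$ and $j\le p$. Unless $j=1$ and $a=0$, it involves only the coefficients of $Q,\dots,Q^{p-1}$ in $t$. Its valuation is then at least $-1$ by \eqref{eq:small}, so it is negligible as $n\ge4$. Multiplying by $p^{n-1}$, we find
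\begin{equation}\label{eq:Ftheta}
F\equiv\Theta_w,\qquad\text{where }w(-z)=[F]_+ .
\end{equation}

Curves of class $(0,e)$ lie in the fibers and are unobstructed. So an invariant of this class with a point insertion is an invariant of $\PP^{r-1}$. Put $\theta=x\,d/dx$ and $\bar A(x)=A((-1)^rx)$. By \eqref{eq:givental},
$$
(\pt,\Theta_{\xi^i}(-z))\equiv(-z)^i\,\theta^i\bar A(x)\qquad(0\le i\le r-1).
$$
We combine this with Lemma \ref{lem:F}, \eqref{eq:poly} and \eqref{eq:Ftheta}. Since $\binom{2m}m$ is prime to $p$, the series $z^{p+1-n+i}A\,\theta^i\bar A$ is congruent to one without negative powers of $z$. We have $1-n+i\le r-n\le0$. Hence
$$
A\,\theta^i\bar A=P_i\quad\text{in }\F_p[x]/(x^p)\qquad(0\le i\le r-1)
$$
for polynomials $P_i\in\F_p[x]$ of degree at most $p/r$, with $P_0(0)=1$. Since $\theta^r\bar A\equiv(-1)^rx\bar A$, the same equation holds for $i=r$ with $P_r=(-1)^rxP_0$. It follows that
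$$
P_0\,\theta P_i-P_i\,\theta P_0=P_0P_{i+1}-P_1P_i\qquad(0\le i\le r-1)
$$
modulo $x^p$. Both sides have degree at most $2p/r+1<p$, so these are identities in $\F_p[x]$. The rational functions $y_i=P_i/P_0$ therefore satisfy
$$
y_{i+1}=\theta y_i+y_1y_i,\qquad y_r=(-1)^rx .
$$
Let $\deg$ denote the order of the pole at infinity. The operator $\theta$ does not increase it. If $\deg y_1\le0$, then $\deg y_r\le0$. If $\deg y_1>0$, then $\deg y_r=r\deg y_1\ge4$. Both contradict $\deg y_r=1$. So \eqref{eq:hyp} is false, and Theorem \ref{thmD} is proved. \qed

\end{document}
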